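\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bE}{\mathbb E}
\newcommand{\bT}{\mathbb T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\idty}{\mathbf 1}
\newcommand{\vep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\LA}{\langle}
\newcommand{\RA}{\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\step}{\par\smallskip\noindent$\bullet$\ }

\begin{document}
\title{The Density of States for Poisson Potentials}
\author{Claude}
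\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove Wegner's estimate at all energies and intensities for Schr\"odinger
operators with Poisson potentials on $\bR^d$, $d\ge2$, for a large class of
repulsive and attractive impurities. So the density of states exists and is
locally bounded. In the repulsive case it is also locally bounded away from
zero at positive energies.
\end{abstract}
\tableofcontents

\section{Introduction}\label{sec1}

In 1981 Wegner \cite{We81} showed that disorder smoothes the spectrum of a
lattice Schr\"odinger operator: the mean number of eigenvalues in an interval
is at most a constant times the volume times the length of the interval.
His estimate has since become a basic tool in the theory of random operators.
One would expect it to hold for the standard model of an amorphous solid,
identical impurities placed at the points of a Poisson process.

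In the continuum it is known for alloy type potentials, see \cite{CH94} and,
for the optimal form, \cite{CHK07}. A lower bound is proved in \cite{Ge19}.

Those proofs, however, use random coupling constants, on which the eigenvalues
depend monotonically. The only continuous random variables of a Poisson
potential are the positions. The derivative of an eigenvalue with respect to a
position is, up to sign, the force which the eigenfunction exerts on that
impurity, and this force may vanish. To our knowledge, for $d\ge 2$ neither
absolute continuity nor H\"older continuity of the integrated density of
states has been proved for any non-zero compactly supported single site
potential. See \cite{LMW03} for a survey of the model.

We show that it is locally Lipschitz continuous on all of $\bR$, for every
$d\ge2$ and every intensity (Theorem \ref{thm:W} and Corollary \ref{cor:dos}).
This covers the smooth radial bumps of either sign which are monotone near the
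edge of their support, and many non-radial or sign-changing potentials.
For $d=1$ the statement is false (Remark \ref{rem:sharp}). For repulsive
impurities we also obtain the reverse inequality (Theorem \ref{thm:low}).

Earlier work on the Poisson model did without such an estimate. Localization
was proved for $d=1$ by Stolz \cite{St95}, and at the bottom of the spectrum in
all dimensions by Germinet, Hislop and Klein \cite{GHK07}. The latter use the
method of Bourgain and Kenig \cite{BK05}, which leads to log-H\"older
continuity inside the region of localization \cite{GK13}. For recent progress
on the related Bernoulli model see \cite{LLZ26}. The deterministic bounds of
\cite{BKl13,KT16} are log-H\"older, too, and are restricted to $d\le3$.

For random displacements of a lattice a Wegner estimate is known near the
bottom of the spectrum \cite{KLNS12}. There, as in \cite{Kl95} and in the
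magnetic problem of \cite{EH12}, a lower bound on the gradient of the
eigenvalues takes the place of monotonicity. We follow that principle.

Our gradient bound comes from an idea in classical mechanics. Knauf and
Schumacher \cite[Section 7]{KS11} noticed that finite sums of translates of one
single site potential can imitate a prescribed shape, and that such clusters
occur all over a Poisson configuration. They built walls and, for attractive
impurities, radial wells, in order to trap orbits and disprove ergodicity.
Here walls and radial wells serve to build clusters on which \emph{every}
solution of the Schr\"odinger equation exerts a force. We call them pistons.

The paper is arranged as follows. Section \ref{sec2} contains the model and
the main result. Pistons are constructed in Section \ref{sec3}. They are rare,
and the potential between them is unbounded. In Section \ref{sec4} we show that
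the constant of unique continuation to a piston nevertheless has finite
moments. Section \ref{sec5} bounds the number of eigenvalues which cross a
given energy when one impurity moves, and completes the proof.
The lower bound is the subject of Section \ref{sec6}.

\section{Poisson Potentials}\label{sec2}

We write $|A|$ for Lebesgue measure, $\|\psi\|_A$ for the norm in $L^2(A)$, and
$B_r(x)$ for open balls, with $B_r:=B_r(0)$. Constants $C,c>0$ may change from
line to line.

Let $d\ge2$, let $J\ni1$ be a finite set, and let $W_j\in C^1_c(\bR^d,\bR)$,
$j\in J$, be single site potentials supported in $B_D$. Let $\beta$ be the law
of the Poisson process $\omega$ on $\bR^d\times J$ with intensities $\rho_j>0$.
The operator
\[
H_\omega:=-\Delta+V_\omega,\qquad
V_\omega(x):=\sum_{(\xi,j)\in\omega}W_j(x-\xi),
\]
is $\beta$--a.s.\ essentially self-adjoint on $C_c^\infty(\bR^d)$, see
\cite{PF92}. Its \emph{density of states measure} is
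\[
\nu(I):=\bE\,\tr\bigl(\idty_{[0,1]^d}\,\idty_I(H_\omega)\,\idty_{[0,1]^d}\bigr).
\]
Repeating the points in $[0,L)^d$ periodically, we get an operator
$H_L=-\Delta+V_L$ on the torus $\bT_L:=\bR^d/L\bZ^d$.

Only one of the single site potentials has to meet further conditions.

\begin{defi}\label{def:adm}
$W\in C^1_c(\bR^d,\bR)$ is \emph{monotone at its rim} if for every
$\theta\in S^{d-1}$ there are $s\in\bR$ and $v\in\bR^d$ such that, on the half
space $\{x\mid\LA x,\theta\RA>s\}$, the derivative $\pa_vW$ is non-positive and
not identically zero. It is \emph{admissible} if in addition
\begin{itemize}
\item[(A)] $\int W(x)e^{\LA k,x\RA}\,dx\ge0$ for some $k\in\bR^d$, or
\item[(B)] $W\le0$, and $W$ is smooth and rotation invariant.
\end{itemize}
\end{defi}

\begin{example}[Admissible Potentials]
A non-zero radial function $W(x)=w(|x|)$ is monotone at its rim if $w$ is
monotone near the right end of its support; take $v=\pm\theta$. So is a
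non-zero product $\prod_iw_i(x_i)$ of functions $w_i\ge0$ which are monotone
near both ends of their supports; take $v=\pm e_i$ with $\theta_i\neq0$.
Condition (A) holds whenever $\int W\ge0$, in particular for $W\ge0$.
\end{example}

\begin{theorem}[Wegner Estimate]\label{thm:W}
Let $W_1$ be admissible and $I_0\subseteq\bR$ a compact interval. Then there
are $C,c>0$ and, for all large $L$, events $\Omega_L$ with
$\beta(\Omega_L)\ge1-e^{-cL^d}$ such that for all intervals $I\subseteq I_0$
\begin{equation}\label{eq:W}
\bE\bigl(\idty_{\Omega_L}\tr\idty_I(H_L)\bigr)\le C\,L^d\,|I| .
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:dos}
If $W_1$ is admissible, then $\nu$ is absolutely continuous with a locally
bounded density. In particular $\idty_Z(H_\omega)=0$ $\beta$--a.s.\ for every
Borel set $Z\subseteq\bR$ with $|Z|=0$.
\end{corollary}

\begin{proof}
The measures $\nu_L(I):=L^{-d}\,\bE\tr\idty_I(H_L)$ converge vaguely to $\nu$.
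We recall the standard reason. By the Feynman--Kac formula, with the heat
kernel $p_t$ and Brownian bridges $b$ from $0$ to $m$,
\[
\int e^{-tE}d\nu_L(E)=\sum_{m\in L\bZ^d}p_t(m)\,\mathbf E^{0,m}
\exp\Bigl(\sum_j\rho_j\int_{\bT_L}\bigl(e^{-\int_0^tW_j(b_s-x)\,ds}-1\bigr)dx\Bigr).
\]
By Jensen's inequality the exponent is at most
$\sum_j\rho_j\int(e^{t|W_j|}-1)$. So for each $t>0$ the sum tends to the term
$m=0$ with $\bT_L$ replaced by $\bR^d$, which is the Laplace transform of $\nu$
\cite{PF92}.

Now $\tr\idty_{I_0}(H_L)\le CL^d(1+n)^{d/2}$, where $n$ is the number of points
in $[0,L)^d$. By the Cauchy--Schwarz inequality the complement of $\Omega_L$
contributes $o(1)$ to $\nu_L(I_0)$. Thus \eqref{eq:W} gives $\nu(I)\le C|I|$
for open intervals $I\subseteq I_0$. The last claim follows from $\nu(Z)=0$ by
stationarity.
\end{proof}

\begin{remark}[Scope of the Theorem]\label{rem:sharp}
\leavevmode
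\begin{enumerate}
\item An exceptional event is needed in \eqref{eq:W}. With probability
$\exp(-L^d\sum_j\rho_j)$ there are no points, so $\nu_L$ has atoms.
\item For $d=1$ the corollary fails, as is known from the study of impurity
bands \cite{FL60}. Take one species with $W\le0$ and intensity $\rho$, and let
$-\gamma^2$ be an eigenvalue of $-d^2/dx^2+W$. The points with no neighbour
within distance $r$ have density $\rho e^{-2\rho r}$. They carry disjointly
supported quasimodes with error $Ce^{-\gamma r/2}$. So
$\nu([-\gamma^2-\vep,-\gamma^2+\vep])\ge c\,\vep^{4\rho/\gamma}$.
\item We do not know whether admissibility is necessary. Our proof does not
cover, for instance, potentials which oscillate infinitely often at the rim,
or non-radial $W\le0$.
\end{enumerate}
\end{remark}

\section{Pistons}\label{sec3}

We write $W:=W_1$. For $\xi=(\xi_1,\dots,\xi_n)\in(\bR^d)^n$ and real
$\psi\in L^2_{\rm loc}(\bR^d)$ let
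\[
V_\xi:=\sum_{i=1}^nW(\cdot-\xi_i),\qquad
F_i(\psi):=\int\nabla W(x-\xi_i)\,\psi(x)^2\,dx .
\]

\begin{defi}
A configuration $\xi^*$ is a \emph{piston} at energy $E_0$ if there are
$R,\vep,C>0$ with the following property. If $|\xi-\xi^*|\le\vep$,
$|E-E_0|\le\vep$, and a real $\psi\in L^2_{\rm loc}(\bR^d)$ solves
$(-\Delta+V_\xi)\psi=E\psi$ on $B_R$, then
\begin{equation}\label{eq:piston}
\|\psi\|_{B_R}^2\le C\sum_i|F_i(\psi)| .
\end{equation}
\end{defi}

It is essential that no assumption is made on the growth of $\psi$.

\begin{proposition}\label{prop:piston}
If $W$ is admissible, there is a piston at every $E_0\in\bR$.
\end{proposition}

\noindent{\bf Plan of the proof and preparations}
\step A piston consists of a ring and a core. The ring detects the solutions
which are much larger near $\pa B_R$ than inside.
\step In case (A) the core is a wall, which leaves no other solutions. In case
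(B) it is a deep well, which focuses the other solutions and thereby detects
them.

\begin{lemma}[The Ring]\label{lem:ring}
For every large $R$ there are $\delta\in(0,1)$, $K_0\ge1$, finitely many points
$a_i$ with $|a_i|\ge R-D$, and vectors $v_i$, such that for
$|\xi_i-a_i|\le\delta$
\begin{equation}\label{eq:ring}
-\sum_i\pa_{v_i}W(\cdot-\xi_i)\;\ge\;\idty_{B_R}-K_0^2\,\idty_{B_{R-\delta}} .
\end{equation}
Consequently, for every configuration containing these $\xi_i$,
\begin{equation}\label{eq:ring2}
\|\psi\|^2_{B_R}\le K_0^2\|\psi\|^2_{B_{R-\delta}}+C\sum_i|F_i(\psi)| .
\end{equation}
\end{lemma}

\begin{proof}
For $\theta\in S^{d-1}$ take $s,v$ from Definition \ref{def:adm} and a point $y$
of the half space with $\pa_vW(y)<0$. For some $\vep>0$, all $x$ with
$\pa_vW(x)>0$ satisfy $\LA x-y,\theta\RA\le-\vep$. Since $|x-y|\le2D$, the same
$v$ and $y$ work, with $\vep/2$, for directions near $\theta$. By compactness
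we can thus take $\vep$ independent of $\theta$.

Put $a:=R\theta-y$. The function $-\pa_vW(\cdot-a)$ is positive at $R\theta$.
Where it is negative we have
\[
|x|^2\le R^2-2R\vep+4D^2\le(R-\vep/2)^2 ,
\]
provided $R\ge4D^2/\vep$. So a finite sum of such functions is positive on
$\pa B_R$, and each term is non-negative for $|x|>R-\vep/2$. By uniform
continuity \eqref{eq:ring} holds for small $\delta$, after multiplying the
$v_i$ by a large number.
\end{proof}

\begin{lemma}[The Wall]\label{lem:wall}
If $W\ne0$ satisfies {\rm(A)}, then for all $R,h>0$ there is a finite
configuration $\xi$ with $V_\xi\ge h$ on $B_R$.
\end{lemma}

\begin{proof}
Let $\tilde W:=We^{\LA k,\cdot\RA}$, and let $\alpha$ be a multi-index of least
order with $\int\tilde Wx^\alpha\ne0$. A multiple $P$ of $x^\alpha$ satisfies
$\tilde W*P=1$. For large $C$ the function
$p:=(P+C)e^{-\LA k,\cdot\RA}\idty_{B_{R+D}}$ is non-negative, and
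\[
W*p=e^{-\LA k,\cdot\RA}\Bigl(1+C\int\tilde W\Bigr)>0
\quad\text{on }\overline{B_R}.
\]
Approximate $p\,dx/\int p$ weakly by empirical measures of $n$ points. By
equicontinuity, $V_\xi\ge cn$ on $B_R$ for large $n$.
\end{proof}

We will use Caccioppoli's identity. If $-\Delta\psi+q\psi=g$ near the support
of a compactly supported Lipschitz function $\chi$, then
\begin{equation}\label{eq:cacc}
\int|\nabla(\chi\psi)|^2+q\chi^2\psi^2=\int|\nabla\chi|^2\psi^2+\chi^2\psi g .
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:piston} (The Case (A))]
Take a ring, and add a wall so high that $V_\xi-E\ge h$ on $B_R$ for all nearby
$\xi$ and $E$. By \eqref{eq:cacc}
\begin{equation}\label{eq:wall}
\|\psi\|^2_{B_{R-\delta}}\le\frac{4}{h\delta^2}\|\psi\|^2_{B_R}.
\end{equation}
For $h=8K_0^2/\delta^2$ this and \eqref{eq:ring2} give \eqref{eq:piston}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:piston} (The Case (B))]
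\leavevmode
\step As $d\ge2$, we can choose first $b\ge2$ and then $R_0\ge2b+D$ so that,
with $R_1:=R_0+D+1$,
\begin{equation}\label{eq:b}
\bigl|\{b/2+D<|x|<b-D\}\bigr|>b\,|B_{2+D}|,\qquad
|B_{R_0}|>6bR_1\|W\|_1 .
\end{equation}
Fix a ring with $R\ge R_1+1+2D$. Its potential vanishes on $B_{R_1+1}$.

By \cite{BRV13}, for every $n\ge C_d\,t^{d+1}$ there are $n$ points on
$S^{d+1}$ over which each polynomial of degree $\le t$ has the same mean as over
the sphere. Projection to $d$ coordinates maps the uniform measure on $S^{d+1}$
to the uniform measure on the unit ball. By polynomial approximation we thus
get, for every large $n$, points $b_1,\dots,b_n\in\overline{B_{R_0}}$ with
\begin{equation}\label{eq:cub}
\frac1n\sum_if(b_i)=\frac1{|B_{R_0}|}\int_{B_{R_0}}f+\cO(n^{-\infty}),
\end{equation}
uniformly for $f$ in bounded subsets of $C^\infty(B_{R_0+1})$. These points form
the core. Its potential vanishes outside $B_{R_0+D}$ and equals
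$-h_nw+\cO(n^{-\infty})$, where
\[
h_n:=\frac{n\|W\|_1}{|B_{R_0}|},\qquad
w:=\frac{|W|*\idty_{B_{R_0}}}{\|W\|_1}.
\]
The function $w$ is radial, $0\le w\le1$, and $w=1$ on $B_{2b}$.

\step We select $n$ so as to avoid resonances. Let $\lambda_{m,l}(h)$, $l\ge1$,
be the radial eigenvalues of $-\Delta-hw$ on $B_{R_1}$, with Dirichlet
conditions, for spherical harmonics of degree $m$. With the normalized
eigenfunction $\phi$ we have $\lambda_{m,l}'=-\int w\phi^2$. If $h$ is large and
$|\lambda_{m,l}(h)-E_0|\le1$, then $\int w\phi^2\ge h^{-3}$. For otherwise
$\|hw\phi\|\to0$ along a sequence, and a subsequence would converge to a
Dirichlet eigenfunction of $-\Delta$ vanishing on $B_{2b}$.

Let $\Lambda$ be large. It follows that for each $(m,l)$ at most one $n$ with
$h_n\in[\Lambda,2\Lambda]$ has $|\lambda_{m,l}(h_n)-E_0|\le\Lambda^{-4}$. Moreover
$\lambda_{m,l}(h)\ge(2l/R_1)^2-h$, since the $l$-th positive zero of a Bessel
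function of non-negative order exceeds $2l$. So only $l\le R_1\sqrt\Lambda$
matter, and the degrees $m\le4b\sqrt\Lambda$ exclude at most $5bR_1\Lambda$
values of $n$. By \eqref{eq:b} there remains an $n$ with
$h_n\in[\Lambda,2\Lambda]$ and
\begin{equation}\label{eq:nonres}
|\lambda_{m,l}(h_n)-E_0|>\Lambda^{-4}\qquad(m\le4b\sqrt\Lambda,\ l\ge1).
\end{equation}

\step Suppose that along a sequence $\Lambda\to\infty$ ring and core do not form
a piston. For fixed $\Lambda$ take $\xi\to\xi^*$, $E\to E_0$ and solutions of
norm one on $B_R$ whose forces tend to zero. A subsequence converges locally
uniformly on $B_R$. By \eqref{eq:ring2} its limit $\psi$, a solution for
$\xi^*$ and $E_0$, satisfies
\begin{equation}\label{eq:tame}
\|\psi\|_{B_R}\le1,\qquad\|\psi\|_{B_{R-\delta}}\ge1/K_0 ,
\end{equation}
and it exerts no force on the core. So $\Phi:=|W|*\psi^2/\|W\|_1$ has
$\nabla\Phi(b_i)=0$ for all $i$. The derivatives of $\Phi$ on $B_{R_0+1}$ are
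bounded uniformly in $n$. Applying \eqref{eq:cub} to $|\nabla\Phi|^2$, and then
Poincar\'e's inequality, we get
\[
\|\Phi-c_n\|_{B_{R_0}}=\cO(n^{-\infty}),\qquad
c_n:=\frac1{|B_{R_0}|}\int w\psi^2 .
\]
For the masses $\mu(r,r'):=\int_{r<|x|<r'}\psi^2$ this implies, up to
$\cO(n^{-\infty})$,
\begin{equation}\label{eq:mass}
\mu(1,2)\le c_n|B_{2+D}|,\qquad
\mu(b/2,b)\ge c_n\bigl|\{b/2+D<|x|<b-D\}\bigr| .
\end{equation}

\step We now show that the mass grows only linearly with the radius. Split
$\psi=\psi_1+\psi_2+\psi_3$ according to the degrees $m\le\Lambda^{1/8}$,
$\Lambda^{1/8}<m\le4b\sqrt\Lambda$ and $m>4b\sqrt\Lambda$. Each part satisfies
$(-\Delta-h_nw-E_0)\psi_i=\cO(n^{-\infty})$ in $L^2(B_{R_1+1})$.

On the annulus $\bigl||x|-R_1\bigr|<1$ there is no potential. So on the annulus
of half that width all derivatives of $\psi$ are bounded, and
$\psi_2=\cO(n^{-\infty})$ in $H^1$. Cutting $\psi_2$ off radially there and
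using \eqref{eq:nonres}, we get $\|\psi_2\|_{B_b}=\cO(n^{-\infty})$.

For $\psi_3$ the centrifugal term on $B_{2b}$ is at least $4\Lambda$, whereas
$h_n+E_0\le3\Lambda$. So for radial $\chi$ supported in $B_{2b}$,
\eqref{eq:cacc} gives
$\Lambda\|\chi\psi_3\|^2\le\|\psi_3\nabla\chi\|^2+\cO(n^{-\infty})$.
By iteration $\|\psi_3\|_{B_b}=\cO(n^{-\infty})$.

Finally put $y(r):=r^{(d-1)/2}\psi_1(r\,\cdot)\in L^2(S^{d-1})$ and
$k^2:=h_n+E_0$. On $[1,b]$ we have $y''+k^2y=r^{-2}Ay+\cO(n^{-\infty})$ with an
operator of norm $\|A\|\le C\Lambda^{1/4}=o(k)$. Let
$a^2:=\|y(1)\|^2+k^{-2}\|y'(1)\|^2$. By variation of constants
\[
y(r)=y(1)\cos k(r-1)+k^{-1}y'(1)\sin k(r-1)+o(a)+\cO(n^{-\infty}).
\]
Hence $\mu(r,r')=\bigl(\frac{r'-r}2+o(1)\bigr)a^2+\cO(n^{-\infty})$ for
$1\le r<r'\le b$, and so
\[
\mu(b/2,b)\le b\,\mu(1,2)+\cO(n^{-\infty}).
\]

\step Comparison with \eqref{eq:b} and \eqref{eq:mass} shows
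$c_n=\cO(n^{-\infty})$, so that $\|h_nw\psi\|\to0$. As $\Lambda\to\infty$, a
subsequence of the $\psi$ therefore converges in $L^2_{\rm loc}(B_R)$ to a
solution for the ring alone which vanishes on $B_{2b}$. By unique continuation
it is zero. This contradicts \eqref{eq:tame}.
\end{proof}

\section{Unique Continuation to a Piston}\label{sec4}

By compactness it suffices to prove Theorem \ref{thm:W} for
$I_0=[E_0-\vep,E_0+\vep]$, with $\vep$ belonging to a piston $\xi^*$ at $E_0$.
Being a piston is an open condition, so we may take the $\xi_i^*$ distinct.
Choose disjoint cubes $C_i\ni\xi_i^*$ such that \eqref{eq:piston} holds for
$\xi\in\prod_iC_i$. After a change of the unit of length, $D\le1/8$, and both
$B_R$ and the supports of all $W(\cdot-\xi_i)$ lie in $B_{1/8}$. From now on
constants may depend on the piston.

We divide $\bT_L$ into $\lfloor L\rfloor^d$ equal cubic cells and lift
everything periodically to $\bR^d$. The centres form a lattice $\cL$. The cell
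$Q_y$, $y\in\cL$, contains $n_y$ points. We call $z\in\cL$ a \emph{piston site}
if $Q_z$ contains one point of mark $1$ in each $z+C_i$ and no other points.
Then $V_L$ is the potential of the piston on $B_{1/4}(z)$. For distinct cells of
the torus these events are independent, with probability bounded below
uniformly in $L$.

An integer $r\in[r_0,L/20]$ is a \emph{good radius} for $x\in\cL$ if
\begin{equation}\label{eq:good}
B_r(x)\text{ contains at least }c_1r^d\text{ piston sites},\qquad
\sum_{|y-x|\le8r}n_y\log n_y\le C_1r^d .
\end{equation}
A Poisson variable $n$ has $\bE\,e^{\frac12n\log n}<\infty$. So by Chernoff's
bound, for suitable $c_1,C_1$ and large $r_0$,
\begin{equation}\label{eq:tail}
\beta(r\text{ is not good for }x)\le e^{-cr^d}.
\end{equation}

In the spirit of \cite{RV13} we call $x\in\cL$ \emph{dominant} for a real
eigenfunction $\psi$ of $H_L$ if
$\|\psi\|_{Q_y}\le e^{|x-y|}\|\psi\|_{Q_x}$ for all $y\in\cL$. For each $y$, a
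maximizer $x$ of $e^{-|x-y|}\|\psi\|_{Q_x}$ is dominant, and
$\|\psi\|_{Q_y}\le e^{-|x-y|}\|\psi\|_{Q_x}$. Summation over one period gives
\begin{equation}\label{eq:dom}
\|\psi\|^2_{\bT_L}\le C\sum_{x\in\cL\cap[0,L)^d\ \rm dominant}\|\psi\|_{Q_x}^2 .
\end{equation}

\begin{proposition}\label{prop:uc}
Let $\psi$ be a real eigenfunction of $H_L$ with eigenvalue $E\in I_0$, let $x$
be dominant for $\psi$, and let $r$ be a good radius for $x$. Then there is a
piston site $z\in B_r(x)$ with
\[
\|\psi\|_{B_R(z)}\ge e^{-\kappa(r)}\|\psi\|_{Q_x},\qquad
\kappa(r):=Cr^d(\log r)^{-1/3}.
\]
\end{proposition}

In view of \eqref{eq:tail}, what matters is that $\kappa(r)=o(r^d)$. Estimates
in terms of $\sup|V|$, like that of \cite{BK05}, do not give this in low
dimensions, since \eqref{eq:good} allows about $r^d/\log r$ points in one cell.

We normalize $\|\psi\|_{Q_x}=1$ and put $q:=V_L-E$. Then $q\in C^1$,
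$\psi\in C^2$, and $|q|\le Cr^d$ on $B_{7r}(x)$. Interior elliptic estimates and
dominance give
\begin{equation}\label{eq:ell}
|\psi(p)|+|\nabla\psi(p)|\le r^C\|\psi\|_{B_{R/4}(p)}\le e^{C'r}
\qquad(p\in B_{6r}(x)).
\end{equation}
The next lemma uses a frequency function, cf.\ \cite{Ku98}. Only a radial
integral of the potential and of its gradient enters.

\begin{lemma}\label{lem:freq}
For $z\in B_r(x)$ and $R\le\ell\le r$,
\[
\|\psi\|_{B_\ell(z)}\ge
\exp\Bigl(-C\,\frac{r^{1+d/2}}{\sqrt{\log r}}\,\log\frac{4r}\ell\Bigr).
\]
\end{lemma}

\begin{proof}
\leavevmode
\step For $s\le\log4r$ let
$v(s):=e^{(d-2)s/2}\psi(z+e^s\,\cdot)\in L^2(S^{d-1})$. Then
\[
v''=(A+Q)v,\qquad A:=-\Delta_{S^{d-1}}+\tfrac{(d-2)^2}4,\qquad
Q(s):=e^{2s}q(z+e^s\,\cdot).
\]
Put $m(s):=\|Q'(s)\|_\infty$. We have
\[
T:=\int_{-\infty}^{\log4r}m\,ds\le
Cr^2\int_0^{4r}\max_{\pa B_t(z)}\bigl(|q|+|\nabla q|\bigr)\,dt
\le\frac{Cr^{d+2}}{\log r}.
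\]
Indeed, $E$ and the cells with $n_y\le\sqrt r$ contribute $\cO(r^{3/2})$ to the
last integral. Every other cell contributes $\cO(n_y)$, and by \eqref{eq:good}
these $n_y$ add up to $\cO(r^d/\log r)$.

\step Let $M:=\|v\|^2$ and $P:=\|v'\|^2-\LA v,(A+Q)v\RA$. Then
$P'=-\LA v,Q'v\RA$ and $P(-\infty)=0$. Where $M>0$ we define
\[
N:=\frac{M'}{2M},\qquad g(s):=\frac1{M(s)}\int_{-\infty}^smM .
\]
So $|P|\le gM$ and $g'=m-2Ng$. Since $\LA v,v'\RA'=2\|v'\|^2-P$, the
Cauchy--Schwarz inequality gives $N'\ge-g$. Hence
\begin{equation}\label{eq:mono}
(N^2-g)'\ge-m\qquad\text{wherever }N\ge0 .
\end{equation}

\step Let $M^*(s):=\sup_{s'\le s}M(s')$. From
$1\le\|\psi\|^2_{B_{2r}(z)}=\int_{-\infty}^{\log2r}Me^{2s}ds$ we get
$M^*(\log2r)\ge1/(2r^2)$. By \eqref{eq:ell}, $M(\log4r)\le e^{Cr}$.

Consider $s_1\le\log2r$ with $M(s_1)=M^*(s_1)>0$, so that $g(s_1)\le T$. Suppose
$N(s_1)>\bar N:=\sqrt{2T}+C_2r$. By \eqref{eq:mono}, $N^2>(C_2r)^2$ for
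$s\ge s_1$ as long as $N$ stays positive. So $N>C_2r$ on all of
$[s_1,\log4r]$, and $M(\log4r)\ge4^{C_2r}M^*(\log2r)$. For a large constant
$C_2$ this is impossible.

The function $M^*$ is locally Lipschitz, and locally constant where $M<M^*$.
Thus $(M^*)'\le2\bar NM^*$ a.e.\ on $(-\infty,\log2r]$, and by \eqref{eq:ell}
\[
\frac1{2r^2}\le\Bigl(\frac{4r}\ell\Bigr)^{2\bar N}M^*\bigl(\log\tfrac\ell2\bigr)
\le\Bigl(\frac{4r}\ell\Bigr)^{2\bar N}r^C\|\psi\|^2_{B_\ell(z)} .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:uc} (The Case $d\ge3$)]
Apply Lemma \ref{lem:freq} with $\ell=R$ at any piston site in $B_r(x)$. Here
$1+d/2<d$.
\end{proof}

In the plane this choice would give the exponent $r^2\sqrt{\log r}$, which is
too large. So we stop at an intermediate radius and then use many pistons at
once, by means of a weight with many logarithmic poles as in \cite{DF90}.

\begin{proof}[Proof of Proposition \ref{prop:uc} (The Case $d=2$)]
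\leavevmode
\step Let $\ell:=r/\log r$, and consider the squares $S$ of a grid of mesh
$\ell/2$ which meet $B_r(x)$. Let $k_S$ be the number of piston sites in
$S\cap B_r(x)$, and let $a_S$ be the sum of $1+n_y$ over the $y\in\cL$ within
distance $7\ell$ of $S$. By \eqref{eq:good}, $\sum k_S\ge c_1r^2$ and
$\sum a_S\le Cr^2$. So some square has $k_S\ge ca_S$. Also $a_S\ge c\ell^2$ and
$k_S\le C\ell^2$.

We move the origin to one of the piston sites counted by $k_S$. Then $B_\ell$
contains piston sites $z_1,\dots,z_k\in B_r(x)$ with $k\ge c\ell^2$, and
$\sum_{|y|\le7\ell}(1+n_y)\le C\ell^2$. By Lemma \ref{lem:freq}
\begin{equation}\label{eq:first}
\|\psi\|_{B_\ell}\ge e^{-C\kappa_1},\qquad
\kappa_1:=\frac{r^2\log\log r}{\sqrt{\log r}} .
\end{equation}

\step Put
\[
a(p):=C_3\sum_{|y|\le7\ell}\frac{1+n_y}{(1+|p-y|^2)^2}.
\]
For large $C_3$ we have $a\ge\max(8,2|q|)$ on $B_{5\ell}$. The logarithm of each
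term has Laplacian $\ge-8$, and hence $\Delta\log a\ge-8$.

For $f\in C_c^1$ and real $\phi$, smooth near the support of $f$, integration by
parts gives the classical inequality
$\int|\bar\pa f|^2e^{2\phi}\ge\frac12\int\Delta\phi\,|f|^2e^{2\phi}$.
Let $u\in C^2_c(B_{5\ell})$ be real, and let $\Delta\phi=a$ near its support. We
apply the inequality to $f=\pa u$, and then to $f=u$ with the weight
$\phi+\frac12\log a$:
\[
\int|\Delta u|^2e^{2\phi}\ge2\int a|\nabla u|^2e^{2\phi}
\ge4\int a(a-4)u^2e^{2\phi}\ge\int a^2u^2e^{2\phi}.
\]
Since $a\ge\max(8,2|q|)$, this implies
\begin{equation}\label{eq:carl}
\|e^\phi u\|\le\|e^\phi(\Delta-q)u\| .
\end{equation}

\step For $\tau>0$ we take $\phi:=\phi_1+\tau\phi_2$ with
\[
\phi_1:=\frac1{2\pi}\log|\cdot|*a,\qquad
\phi_2(p):=-\frac1k\sum_{j=1}^k\log\frac{|p-z_j|}\ell .
\]
On $B_{5\ell}$ we have $|\phi_1|\le C\ell^2\log\ell\le C\kappa_1$. Furthermore
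$\phi_2\ge-\log2$ on $B_\ell$ and $\phi_2\le-\log3$ outside $B_{4\ell}$. The
$z_j$ are distinct points of $\cL$, so $\phi_2\le C\ell^2/k\le C$ outside the
discs $B_{R/4}(z_j)$.

Let $\chi\in C_c^\infty(B_{5\ell})$ vanish on these discs and equal one on
$B_{4\ell}\setminus\bigcup_jB_{R/2}(z_j)$, with derivatives bounded
independently of $r$. Put $\sigma:=\max_j\|\psi\|_{B_R(z_j)}$. From
\eqref{eq:carl} for $u=\chi\psi$ and from \eqref{eq:ell} we get
\[
\|\psi\|_{B_\ell}\le e^{C\kappa_1}\bigl(e^{C\tau}\sigma+(2/3)^\tau\bigr).
\]
Let $\tau$ be a large constant times $\kappa_1$. Then \eqref{eq:first} yields
$\sigma\ge e^{-C\kappa_1}\ge e^{-\kappa(r)}$.
\end{proof}

\section{Level Crossings}\label{sec5}

Let $E_1\le E_2\le\dots$ be the eigenvalues of $H_L$, and $(\psi_m)$ a
measurably chosen real orthonormal eigenbasis.

We recall a consequence of first order perturbation theory. Let the potential
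depend on a parameter $t$, being $C^1$ in $t$ with values in $L^\infty$, and let
$U_t:=\pa_tV$. The $E_m$ are Lipschitz in $t$, so for a.e.\ $t$ all of them are
differentiable. At such $t$
\begin{equation}\label{eq:FH}
\LA\psi_m,U_t\psi_{m'}\RA=E_m'(t)\,\delta_{mm'}\qquad\text{if }E_m(t)=E_{m'}(t).
\end{equation}
Indeed, the right derivatives of a group of equal eigenvalues are the
eigenvalues of the compression of $U_t$ to the eigenspace, in increasing order.
The left derivatives are the same numbers in decreasing order. So the
compression is scalar.

Now let $z$ be a piston site, and let $t$ be one cartesian coordinate of one of
its points. It ranges over an interval of fixed length. For $K\ge1$ we say that
an eigenfunction $\psi$ is \emph{$K$--responsive} to $t$ if
\[
\|\psi\|^2_{B_{1/4}(z)}<K\,|\LA\psi,U_t\psi\RA| ,
\]
and we set
\[
X_t(I,K):=\sum_{m:\ \psi_m\ K\text{--responsive}}
\idty_I(E_m)\,|\LA\psi_m,U_t\psi_m\RA| .
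\]

\begin{lemma}\label{lem:cross}
For all intervals $I\subseteq I_0$, uniformly in $L$ and in the rest of the
configuration,
\[
\int X_t(I,K)\,dt\le CK^{d+1}|I| .
\]
\end{lemma}

\begin{proof}
\leavevmode
\step By \eqref{eq:FH} and the area formula the integral equals
$\int_I\#(E)\,dE$. Here $\#(E)$ counts the \emph{crossings}, that is, the pairs
$(m,t)$ for which \eqref{eq:FH} holds, $E_m(t)=E$, and $\psi_m$ is
$K$--responsive. We show $\#(E)\le CK^{d+1}$.

\step Consider $k$ different crossings whose parameters $t_1,\dots,t_k$ lie in
an interval of length $\lambda$ and whose derivatives have the same sign, say
positive. Normalize their eigenfunctions $u_1,\dots,u_k$ by
$\LA u_i,U_{t_i}u_i\RA=1$, and put $B:=B_{1/8}(z)$. The potential is bounded by
a constant on $B_{1/4}(z)$, so $\|u_i\|^2_{H^1(B)}\le CK$ by \eqref{eq:cacc}.
Moving the derivative from $W$ to $u_iu_j$, we see that
\[
|\LA u_i,(U_t-U_{t'})u_j\RA|\le CK|t-t'| .
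\]
All $u_i$ belong to the same eigenvalue $E$. So for $t_i\ne t_j$
\[
\int_{t_j}^{t_i}\LA u_i,U_tu_j\RA\,dt
=\bigl\LA u_i,\bigl(H_L(t_i)-H_L(t_j)\bigr)u_j\bigr\RA=0 .
\]
For $t_i=t_j$ and $i\ne j$ we have $\LA u_i,U_{t_i}u_j\RA=0$ by \eqref{eq:FH}.
In all cases
\[
|\LA u_i,U_{t_1}u_j\RA-\delta_{ij}|\le C_4K\lambda .
\]

\step If $C_4Kk\lambda\le\frac12$, this matrix is $\ge\frac12$. As $U_{t_1}$ is
bounded and supported in $B$, the Gram matrix $G$ of the $u_i$ in $L^2(B)$ is
then $\ge c$. The functions $\tilde u_i:=\sum_j(G^{-1/2})_{ij}u_j$ are
orthonormal in $L^2(B)$. By the variational principle and Weyl's law for the
Neumann Laplacian on $B$,
\[
ck^{1+2/d}\le\sum_i\|\tilde u_i\|^2_{H^1(B)}
\le C\sum_i\|u_i\|^2_{H^1(B)}\le CKk .
\]
So $k\le C_5K^{d/2}$.

Take $k:=\lfloor C_5K^{d/2}\rfloor+1$ and $\lambda:=1/(2C_4Kk)$. Then each
interval of length $\lambda$ contains fewer than $k$ crossings of each sign.
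Hence $\#(E)\le CKk^2\le CK^{d+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:W}]
Let $\Omega_L$ be the event that every $x\in\cL$ has a good radius, and let
$r_x$ be the smallest one. By \eqref{eq:tail},
$\beta(\Omega_L)\ge1-e^{-cL^d}$ for large $L$, and
$\beta(r_x=r)\le Ce^{-cr^d}$.

On $\Omega_L$, let $\psi$ be a real eigenfunction with eigenvalue in $I_0$, and
let $x$ be dominant for it. By Proposition \ref{prop:uc} and \eqref{eq:piston}
there are a piston site $z\in B_{r_x}(x)$ and a coordinate $t$ of one of its
points with
\[
\|\psi\|^2_{Q_x}\le Ce^{2\kappa(r_x)}|\LA\psi,U_t\psi\RA| .
\]
By dominance $\|\psi\|_{Q_z}\le e^{r_x}\|\psi\|_{Q_x}$. So $\psi$ is
$K(r_x)$--responsive to $t$, where $K(r):=C'e^{2\kappa(r)+2r}$. With
\eqref{eq:dom} we obtain
\[
\tr\idty_I(H_L)\le C\sum_{x\in\cL\cap[0,L)^d}K(r_x)\sum_tX_t\bigl(I,K(r_x)\bigr).
\]
The inner sum runs over the $\cO(r_x^d)$ coordinates of the pistons in
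$B_{r_x}(x)$.

Condition on the numbers $n_y$ and on the set of piston sites. This determines
$\Omega_L$ and all $r_x$. Each coordinate $t$ is then uniformly distributed on
its interval, independently of everything else. By Lemma \ref{lem:cross}
\[
\bE\bigl(\idty_{\Omega_L}\tr\idty_I(H_L)\bigr)
\le CL^d|I|\sum_{r\ge r_0}r^dK(r)^{d+2}e^{-cr^d}.
\]
The series converges since $\kappa(r)=o(r^d)$.
\end{proof}

\section{No Vanishing in the Repulsive Case}\label{sec6}

Ring and wall also give the second half of Wegner's theorem.

\begin{theorem}\label{thm:low}
Let $W_1\ge0$ be monotone at its rim, and let $I_0\subseteq(0,\infty)$ be a
compact interval. Then there are $C,c>0$ with
\[
c\le\frac{d\nu}{dE}\le C\qquad\text{a.e.\ on }I_0 .
\]
\end{theorem}

\begin{proof}
The upper bound is Corollary \ref{cor:dos}. For the lower bound we construct a
motion of finitely many points which pushes an eigenvalue across each
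$E\in I_0$, whatever the potential is far away. Let $\mathcal N(H)$ be the
number of eigenvalues below $E$ of a Schr\"odinger operator $H$ on $\bT_L$.

\step Choose a ball $B'$ and a real $\phi\in C_c^\infty(B')$ with $\|\phi\|=1$
and $\|\nabla\phi\|^2\le\frac12\min I_0$. By Lemma \ref{lem:wall} there is a
configuration $Y$ with $V_Y\ge h'$ on $B'$. Suppose that the potential of $H$
vanishes on $B'$. For $\psi$ in the spectral subspace of $H+V_Y$ below $E$, and
$\alpha\in\bR$, the quadratic form of $H-E$ at $\psi+\alpha\phi$ is at most
\[
\LA\psi,(H+V_Y-E)\psi\RA-h'\|\psi\|^2_{B'}
+C|\alpha|\,\|\psi\|_{B'}-\tfrac12E\alpha^2 .
\]
We fix $h'$ so large that this is negative for $(\psi,\alpha)\ne0$. Then
\begin{equation}\label{eq:drop}
\mathcal N(H+V_Y)\le\mathcal N(H)-1 .
\end{equation}

\step The points $Y$ are taken from a reservoir inside a wall. Choose a ring
with $V_Y$ supported in $B_{R-1}$, and $s>0$ with $s|v_i|\le\delta/2$. Add a
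wall. For $t\in[0,1]$ place the ring points at $a_i+tsv_i$ and add the
potential $(1-t)V_Y$. By \eqref{eq:ring} the derivative of the total potential
is at least $s\idty_{B_R}-C\idty_{B_{R-\delta}}$, with $C$ independent of the
wall. If the wall is high enough, \eqref{eq:wall} and \eqref{eq:FH} show that
$E_m'\ge0$ a.e.\ where $E_m\le\max I_0$. So $\mathcal N$ does not increase from
$t=0$ to $t=1$.

Let $\xi^0\in(\bR^d)^n$ consist of the ring, the wall and $Y$. Let $\xi^1$
consist of the displaced ring, the wall and $Y+e$, where $e$ is so long that
$B'+e$ has positive distance from the supports belonging to ring and wall.
By \eqref{eq:drop}, $\mathcal N$ is strictly smaller for $\xi^1$ than for
$\xi^0$. The argument applies as well to $\xi^0+\zeta$ and $\xi^1+\zeta$ for all
small $\zeta\in(\bR^d)^n$.

\step Change the unit of length so that $D\le1/8$ and all these supports and
balls lie in $B_{1/8}$, and use the cells of Section \ref{sec4}. Let $A_z$ be
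the event that $Q_z$ contains exactly $n$ points, all of mark $1$. Labelled at
random, they are then independent and uniform in $Q_z$. Let $U^z$ be the
derivative of $V_L$ when they move with velocity $\xi^1-\xi^0$. For normalized
$\psi$ we have $\sum_z\idty_{A_z}|\LA\psi,U^z\psi\RA|\le C$. So
\[
C\,\bE\tr\idty_I(H_L)\ge\sum_{z\in\cL\cap[0,L)^d}
\bE\Bigl(\idty_{A_z}\sum_m\idty_I(E_m)\,|\LA\psi_m,U^z\psi_m\RA|\Bigr).
\]
Along the segment from $\xi^0+\zeta$ to $\xi^1+\zeta$, translated to $z$, every
$E\in I\subseteq I_0$ is attained by some eigenvalue. By the area formula the
integral of the inner sum over the segment, parametrized by $[0,1]$, is at
least $|I|$. Integration over small $\zeta\perp\xi^1-\xi^0$ shows that each term
on the right is at least $c|I|$.

Thus $\nu_L(I)\ge c|I|$. For compact intervals $I$ this inequality passes to the
vague limit $\nu$.
\end{proof}

\end{document}
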